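\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dt}{\partial_t}
\newcommand{\dn}{\partial_n}
\newcommand{\ve}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}

\title[Almost everywhere smoothness of free boundaries]{Almost everywhere smoothness of free boundaries\\ for degenerate diffusion equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nonnegative solutions of the parabolic $p$-Laplace equation with $p>2$, and more generally of $\dt\rho=\Delta_p\rho^m$ with $m(p-1)>1$, have free boundaries, and these can develop singularities. We prove that for arbitrary bounded and compactly supported data the free boundary outside the initial support is a locally Lipschitz graph $t=h(x)$. Off a relatively closed set of Hausdorff dimension at most $n-\ve$ this $n$-dimensional graph is $C^\infty$, and the pressure is $C^\infty$ and non-degenerate up to it. The same holds for the porous medium equation with an arbitrary smooth drift and growth term. No flatness, monotonicity or non-degeneracy is assumed.

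The main point is that a sharp Harnack inequality turns a one-sided bound for the free boundary into two-sided flatness of the solution. We also prove that flatness implies smoothness for all these equations, and that the free boundary of every compactly supported solution of $\dt\rho=\Delta_p\rho^m$ is $C^\infty$ after a finite time.
\end{abstract}

\maketitle

\section{Introduction}

We study nonnegative solutions of the degenerate diffusion equation
\begin{equation}\label{eq}
\dt\rho=\dv\big(\rho\,|\nabla v|^{p-2}\nabla v\big)+\dv(\rho\, b)+\rho\, G,\qquad v=\rho^\gamma,
\end{equation}
with $\gamma>0$, in dimension $n\ge2$, in the following two cases:
\begin{itemize}
\item[(A)] $p>1$ is arbitrary, $b=0$ and $G=0$;
\item[(B)] $p=2$, and $b=b(t,x)$ and $G=G(t,x,v)$ are smooth and bounded together with all their derivatives.
\end{itemize}
Put $m=\gamma+\frac1{p-1}$ and $p'=\frac p{p-1}$. Up to a constant factor, case (A) is the doubly nonlinear equation $\dt\rho=\Delta_p\rho^m$ in the whole range $m(p-1)>1$ in which free boundaries occur. For $m=1$ it is the parabolic $p$-Laplace equation. Case (B) contains the degenerate Fokker--Planck and Fisher--KPP equations and the basic pressure-driven model of tumor growth. The two cases meet in the porous medium equation (PME). The pressure $v$ satisfies
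\begin{equation}\label{press}
D_tv=\gamma v\Delta_pv+|\nabla v|^p+gv,\qquad D_t=\dt-b\cdot\nabla,\quad g=\gamma(\dv b+G).
\end{equation}

Let $\rho$ solve the Cauchy problem with bounded and compactly supported data $\rho_0\ge0$. Its support stays bounded for finite times, so there is a \emph{free boundary} $\partial\{\rho>0\}$. Let $\Phi_t$ be the flow of $-b$; its trajectories are called \emph{streamlines}. In case (A), $\Phi_t$ is the identity. For $a\notin\supp\rho_0$ we define the \emph{arrival time}
\[
h(a)=\inf\{t>0:\ \rho(t,\Phi_t(a))>0\},
\]
and we put
\[
\Omega=\{a\notin\supp\rho_0:\ h(a)<\infty\},\qquad
\Gamma=\big\{\big(h(a),\Phi_{h(a)}(a)\big):\ a\in\Omega\big\}.
\]
We shall see that $\Gamma$ is the part of the free boundary which lies outside the transported initial support. The other part may wait for some time and keep the irregularity of the data, and we do not consider it. Even $\Gamma$ is not smooth in general: fronts collide, and holes close with infinite speed \cite{AG}.

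For the PME, Caffarelli and Friedman \cite{CF} proved that $h$ is H\"older continuous. For non-degenerate data and large times the free boundary is Lipschitz \cite{CVW}, $C^{1,\alpha}$ \cite{CW} and $C^\infty$ \cite{Koch}; for regular non-degenerate data it is smooth for a short time \cite{DH,Koch}. Kienzler, Koch and V\'azquez \cite{KKV} showed that a solution trapped between two nearby traveling waves is smooth, and deduced smoothness for large times without assumptions on the data. Liu, Wang and Zhou \cite{LWZ} recently proved their conjecture that monotonicity in a cone of directions also suffices.

Much less is known beyond the PME. For the $p$-Laplace equation there are Lipschitz and $C^{1,\alpha}$ results for large times under non-degeneracy hypotheses \cite{ZY,Ko}, and smoothness for short times for regular non-degenerate data \cite{DHp,ChW}. With a drift, Kim and Zhang \cite{KZ} obtained $C^{1,\alpha}$ regularity assuming cone monotonicity and an upper bound for $\dt v$; for a growth term and large times see \cite{He}. All these smoothness results work under hypotheses that exclude singularities. They do not say whether the free boundary of a general solution is smooth anywhere during the period in which singularities form.

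In this paper we show that it is smooth outside a closed set of lower dimension. The proof does not use the linearity of the Laplacian or reflection arguments, and for this reason it applies to both (A) and (B).

\subsection{Preliminaries, definitions and main results}
A \emph{weak solution} is a locally bounded distributional solution $\rho\ge0$ of \eqref{eq}, continuous in time with values in $L^1_{loc}$, with $\nabla\rho^m\in L^p_{loc}$. A \emph{local solution} is a weak solution which is a locally uniform limit of positive weak solutions. Solutions of the Cauchy problem have this property, see (F3) below. We use the same names for the pressure. We write $Q_r=(-r,r)\times B_r(0)$, and $\supp v$ is the closure of $\{v>0\}$ in space-time.

\smallskip
\noindent$\bullet$ \emph{Scaling.} Let $x_0(t)$ be a streamline, $O$ an orthogonal matrix and $r,\tau>0$. Then
\begin{equation}\label{scal}
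\tilde v(t,x)=(\tau r^{-p})^{\frac1{p-1}}\;v\big(t_0+\tau t,\ x_0(t_0+\tau t)+rOx\big)
\end{equation}
solves an equation of the same form, whose coefficients satisfy
\begin{equation}\label{scalcoef}
\tilde b(t,0)=0,\qquad |\nabla\tilde b|+|\tilde G|\le K_0\tau,\qquad\text{where } K_0=\sup(|\nabla b|+|G|).
\end{equation}

\noindent$\bullet$ \emph{Traveling waves.} For $b=0$ and $G=0$ the functions $(\xi\cdot x+|\xi|^pt)_+$ are solutions. As in \cite{KKV}, we measure flatness against them.

\begin{definition}
A local solution $v$ in $Q_1$ is \emph{$\delta$-flat} if $b(t,0)=0$, $|\nabla b|+|G|\le\delta^2$, and
\[
(x_n+t-\delta)_+\le v\le(x_n+t+\delta)_+\quad\text{in }Q_1.
\]
A free boundary point is \emph{regular} if, in a space-time neighborhood of it, $\{v>0\}$ is one side of a $C^\infty$ hypersurface, $v$ is $C^\infty$ up to this hypersurface, and $\nabla v\ne0$ on it. Otherwise it is \emph{singular}.
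\end{definition}

The singular points of $\Gamma$ form a relatively closed set $\Sigma$. Our main result is the following.

\begin{theorem}\label{main}
Let $\rho$ solve the Cauchy problem for \eqref{eq}, in case {\rm(A)} or {\rm(B)}, with bounded and compactly supported data $\rho_0\ge0$.
\begin{itemize}
\item[(i)] The set $\Omega$ is open, and $h$ is positive and locally Lipschitz in $\Omega$. For $a\notin\supp\rho_0$, the point $(t,\Phi_t(a))$ is in $\{\rho>0\}$ if and only if $t>h(a)$, and in the free boundary if and only if $t=h(a)$.
\item[(ii)] The point of $\Gamma$ over $a\in\Omega$ is regular if and only if there is $\xi\ne0$ with
\[
h(a')\ge h(a)+\xi\cdot(a'-a)-o(|a'-a|)\quad\text{as }a'\to a .
\]
\item[(iii)] There is $\ve=\ve(n,p,\gamma)\in(0,1)$ such that $\cH^{n-\ve}(\Sigma)=0$. For almost every $t$, the section of $\Gamma$ at time $t$ is a $C^\infty$ hypersurface of $\R^n$ outside a relatively closed set of $\cH^{n-1-\ve}$ measure zero.
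\end{itemize}
\end{theorem}

Thus the regular points are open, dense and of full measure in $\Gamma$, and Darcy's law $D_tv=|\nabla v|^p>0$ holds classically at all of them. The proof needs the following local theorem. For the PME it is due to \cite{KKV}, where it is stated in backward cylinders; our proof is different.

\begin{theorem}\label{flat}
There is $\delta_0=\delta_0(n,p,\gamma)\in(0,\frac18)$ such that, in cases {\rm(A)} and {\rm(B)}, all free boundary points in $Q_{1/2}$ of a $\delta_0$-flat local solution are regular.
\end{theorem}

Without drift and growth we can say more. The arrival time satisfies an elliptic inequality with the \emph{conjugate} exponent, and singularities disappear in finite time.

\begin{theorem}\label{global}
Let $\rho\not\equiv0$ be as in Theorem \ref{main}, in case {\rm(A)}.
\begin{itemize}
\item[(i)] The function $h^{-1/\gamma}$ is $p'$-subharmonic in $\Omega$. Outside a set of $\sigma$-finite $\cH^{n-1}$ measure, every point of $\Sigma$ is a point of infinite speed, that is, $h$ is differentiable there and $\nabla h=0$.
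\item[(ii)] There is a time after which all free boundary points are regular.
\end{itemize}
\end{theorem}

The set $\Sigma$ can have dimension $n-1$. Indeed, in case (A) take radial data whose support is the union of a ball and a disjoint annulus. The gap between them closes along a sphere of local maxima of $h$, and these are singular by Theorem \ref{main} (ii). Our $\ve$ is not explicit, and we do not prove the bound that this example suggests.

\begin{conjecture}
In all cases covered by Theorem \ref{main}, the Hausdorff dimension of $\Sigma$ is at most $n-1$.
\end{conjecture}

\subsection{Outline}
Section \ref{basic} lists the known facts that we use and states five propositions. The key one is proved in Section \ref{s.one}, and Theorem \ref{main} is deduced in Section \ref{s.main}. Sections \ref{s.imp} and \ref{s.mises} contain the proof of Theorem \ref{flat}. The remaining propositions are proved in Sections \ref{s.bern} and \ref{s.bar}, which do not depend on Sections \ref{s.one}--\ref{s.mises}. Theorem \ref{global} is proved in Section \ref{s.glob}. A constant is called \emph{universal} if it depends only on $n$, $p$ and $\gamma$.

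\section{Plan of the proof. Basic propositions}\label{basic}

Let
\[
L(z)=\sup_\xi\,(\xi\cdot z-|\xi|^p)=(p-1)(|z|/p)^{p'}
\]
be the Lagrangian of the eikonal equation $\dt v=|\nabla v|^p$. The key step says that for an approximate supersolution of this equation, an empty moving half-space which nearly touches the free boundary forces flatness. No bound on the size of $v$, from above or below, is assumed.

\begin{proposition}[One-sided flatness]\label{one}
There is a universal $\eta\in(0,\delta_0)$ with the following property. Let $v$ be a local solution in $Q_{1/\eta}$, with $b(t,0)=0$ and $|\nabla b|+|G|\le\eta^2$. Suppose that $(0,0)$ is a free boundary point, that $v=0$ in $\{x_n+t\le-\eta\}$, and that
\begin{equation}\label{HLeta}
v(s,y)\le(1+\eta)\Big(v(t,x)+(t-s)L\Big(\frac{x-y}{t-s}\Big)\Big)+\eta
\end{equation}
for all $(s,y),(t,x)\in Q_{1/\eta}$ with $s<t$. Then $\varrho^{-1}v(\varrho t,\varrho x)$ is $\delta_0$-flat for some $\varrho\in[\eta,1]$.
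\end{proposition}

By Proposition \ref{one} and Theorem \ref{flat}, there is a ball of regular points wherever $h$ is touched from below by a smooth function with nonzero gradient. We produce such contact points at every scale at which the oscillation of $h$ is doubling, and a counting argument gives the dimension bound. This follows the principle that mean porosity lowers dimension \cite{KR}. The use of one-sided contact points in free boundary problems goes back to Caffarelli \cite{Caf}.

Theorem \ref{flat} is obtained by iterating the next statement. We prove it by compactness, in the spirit of \cite{Sav,DS}.

\begin{proposition}[Improvement of flatness]\label{imp}
There are universal $\delta_1,C>0$ and $r\in(0,\frac18)$ such that the following holds. If $v$ is $\delta$-flat, $\delta\le\delta_1$, and $(0,0)$ is a free boundary point, then there is $\xi$ with $|\xi-e_n|\le C\delta$ and
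\[
(\xi\cdot x+|\xi|^pt-r\delta/4)_+\le v\le(\xi\cdot x+|\xi|^pt+r\delta/4)_+\quad\text{in }Q_{2r}.
\]
\end{proposition}

Hypothesis \eqref{HLeta} comes from a Harnack inequality with asymptotically sharp constant. Inequalities of this type are due to Aronson and B\'enilan \cite{AB} and Li and Yau \cite{LY}; see \cite{EV,AuB,LNVV,AHS} for case (A) and \cite{KZ} for drifts. We include a proof covering both our cases. A Hopf--Lax inequality was used to study the arrival time of the incompressible (Hele-Shaw) limit in \cite{CJK,CKM}, and \cite{CKM} proves its Lipschitz continuity in that setting.

\begin{proposition}[Harnack inequality]\label{harn}
Let $\rho$ be as in Theorem \ref{main}. For every $\theta\in(0,1)$ and every compact subset of $(0,\infty)\times\R^n$ there is $K$ such that
\begin{equation}\label{HL}
v(s,x(s))\le e^{K(t-s)}\Big(v(t,x(t))+\theta^{1-p'}\int_s^tL(\dot x+b)\,d\sigma\Big)
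\end{equation}
for all smooth curves $x:[s,t]\to\R^n$ with graph in that set. In case {\rm(A)} we also have
\begin{equation}\label{ABest}
\gamma(p-1)\,t\,\Delta_pv\ge-1\quad\text{in }\{v>0,\ \nabla v\ne0\}.
\end{equation}
\end{proposition}

\begin{proposition}[Non-degeneracy]\label{nondeg}
Let $\rho$ be as in Theorem \ref{main}. Every $a_0\notin\supp\rho_0$ is the center of a ball $B$ with $\inf_Bh>0$ and the following property. For every $T$ there is $C$ such that $h(a')\le h(a)+C|a'-a|$ whenever $a,a'\in B$ and the right-hand side is less than $T$.
\end{proposition}

Finally we need barriers. For a smooth function $\varphi$ with $\nabla\varphi\ne0$ put
\[
\cE[\varphi]=D_t\varphi-|\nabla\varphi|^p-\varphi_+\big(\gamma\Delta_p\varphi+g(t,x,\varphi_+)\big).
\]

\begin{proposition}[Barriers]\label{bar}
Let $v$ be a local solution near a compact cylinder $Q$, which may move with constant velocity. Let $\partial'Q$ be its parabolic boundary, and let $\varphi$ be smooth with $\nabla\varphi\ne0$ on $Q$.
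\begin{itemize}
\item[(i)] If $\cE[\varphi]>0$ on $Q$ and $v<\varphi$ on $\partial'Q\cap\supp v$, then $v\le\varphi_+$ on $Q$.
\item[(ii)] If $\cE[\varphi]<0$ on $Q$ and $v>\varphi$ on $\partial'Q$, then $v\ge\varphi_+$ on $Q$.
\end{itemize}
Moreover, there is a universal $c_0>0$ such that for $\rho$ as in Theorem \ref{main}:
\begin{itemize}
\item[(iii)] If $t_0>0$, $v\le M$ in the tube $\{t_0\le t\le t_0+s,\ |x-\Phi_t(a)|\le R\}$, $v=0$ on its bottom, and $s(M^{p-1}R^{-p}+K_0)\le c_0$, then $v(t,\Phi_t(a))=0$ for $t_0\le t\le t_0+s$.
\end{itemize}
\end{proposition}

We apply (i) and (ii) in the moving coordinates $z=(z',z_n)=(x',x_n+t)$. Let $A_0=\operatorname{diag}(1,\dots,1,p-1)$. For a fixed smooth function $\psi(t,z)$ and small $\delta$, Taylor expansion gives, on bounded sets,
\begin{equation}\label{lin}
\cE[z_n+\delta\psi]=\delta\big(\dt\psi-(p-1)\dn\psi-\gamma(z_n)_+\tr(A_0\nabla^2\psi)\big)+O(\delta^2+|b|+|g|).
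\end{equation}

We use the following known facts.

\smallskip
\noindent{\bf(F1)} Weak solutions have an interior modulus of continuity, and an interior $L^p$ bound for $\nabla\rho^m$, which depend only on $n,p,\gamma$ and on bounds for $\rho$, $b$, $\nabla b$ and $G$. The second statement is the Caccioppoli inequality. For the first see \cite{PV,Iv} in case (A) and \cite{DB} in case (B).

\smallskip
\noindent{\bf(F2)} If in addition $\rho\ge c>0$, then $\nabla v$ has an interior H\"older bound, valid up to the final time, which depends on the same quantities and on $c$. In case (B) this is classical \cite{LSU}. In case (A) it follows from (F1) and the Schauder estimate of \cite{BDGLS} for bounded solutions of $\dt u=\dv(k(t,x)|\nabla u|^{p-2}\nabla u)$ with $k$ positive and H\"older continuous, which holds for all $p>1$. By linear theory, $v$ is then smooth, with estimates, in the open set $\{v>0,\ \nabla v\neq0\}$.

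\smallskip
\noindent{\bf(F3)} On a bounded time interval the solution of the Cauchy problem has bounded support. We may therefore regard it as a solution on a large torus, after cutting off $b$ and $G$ far away. There it is the decreasing limit of the solutions $\rho_j$ with data $\rho_0+1/j$, locally uniformly for $t>0$; see \cite{AL,Otto,Vaz} for existence, comparison and stability. The pressures satisfy $cj^{-\gamma}\le v_j\le C$. In case (B) they are smooth for $t>0$. In case (A), comparison of $v_j$ with $\lambda v_j(\lambda^{p-1}t,x)$ for $\lambda>1$ shows that $t^{1/(p-1)}v_j$ is nondecreasing in $t$ \cite{BC}.

\smallskip
\noindent{\bf(F4)} On $\{y_n\ge0\}$ let $C^\alpha_s$ be the H\"older space of the distance
\[
\frac{|y-\bar y|}{\sqrt{y_n}+\sqrt{\bar y_n}+\sqrt{|y-\bar y|}}+\sqrt{|t-\bar t|},
\]
so that $C^\alpha\subset C^\alpha_s\subset C^{\alpha/2}$ on bounded sets. Let $C^{2+\alpha}_s$ consist of the functions $u$ with $u,\dt u,\nabla u,y_n\nabla^2u\in C^\alpha_s$. Suppose that $u\in C^{2+\alpha}_s$ solves
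\[
\dt u=y_na^{ij}\partial_{ij}u+b^i\partial_iu+cu+f\quad\text{in }Q_R\cap\{y_n\ge0\},
\]
with coefficients in $C^\alpha_s$, with $a^{ij}$ uniformly elliptic, and with $b^n$ bounded below by a positive constant on $\{y_n=0\}$. Then on smaller half-cylinders $\|u\|_{C^{2+\alpha}_s}\le C(\|u\|_{\infty}+\|f\|_{C^\alpha_s})$. This estimate goes back to \cite{DH,Koch}. In this generality it is \cite[Theorem 1.1]{FP}, localized by a cutoff and the interpolation inequalities of \cite[Lemma 3.2]{FP}.

\section{Proof of Proposition \ref{one}}\label{s.one}

Suppose that the statement fails for solutions $v_k$ with $\eta=\eta_k\to0$. Recall that $z_n=x_n+t$.

\subsection{The upper bound}
Along a line with velocity $-pe_n$ the function $z_n$ decreases at the rate $p-1$, and $L(pe_n)=p-1$. We follow such a line from a given point until $z_n=-\eta$, where $v_k=0$. Then \eqref{HLeta} gives $v_k\le(1+\eta)(z_n+\eta)+\eta$ where $z_n>-\eta$. Hence
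\begin{equation}\label{upper}
v_k\le(z_n+o(1))_+\quad\text{uniformly on compact sets.}
\end{equation}
By (F1) a subsequence converges locally uniformly in $\R^{1+n}$ to a function $v_\infty\le(z_n)_+$, which satisfies \eqref{HLeta} with $\eta=0$.

\subsection{A contact point}
Let $\Lambda=(3+2\gamma n)/(p-1)$, fix $\kappa\in(0,1)$ with $\Lambda\kappa\le\frac14$, and put
\[
\psi=|z'|^2+t^2-\Lambda z_n-\tfrac14 .
\]
We claim that $v_\infty=z_n$ at some point with $z_n=\kappa$ and $t\le0$. If not, then for some small $t_2>0$ we have $v_\infty<z_n$ on the face $\{z_n=\kappa\}$ of the cylinder
\[
Q=\{-1\le t\le t_2,\ |z'|\le1,\ |z_n|\le\kappa\}.
\]
Put $\varphi=z_n+\delta\psi$. Fix $\delta>0$ small, and then take $k$ large. On the face $z_n=\kappa$ we have $v_k<\varphi$. The face $z_n=-\kappa$ does not meet $\supp v_k$. On the rest of $\partial'Q$ we have $\psi\ge\frac12$, so $v_k<\varphi$ on $\supp v_k$ there by \eqref{upper}. The bracket in \eqref{lin} is at least $1$ on $Q$, so $\cE[\varphi]>0$. Proposition \ref{bar} (i) gives $v_k\le\varphi_+$ on $Q$. Since $\varphi(0,0)<0$, the origin is not a free boundary point. This contradiction proves the claim.

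\subsection{Conclusion}
Consider any point where $v_\infty=z_n>0$. Near it the gradients converge by (F2), so $v_\infty$ solves the equation with $b=0$, $G=0$. At the point, $\nabla v_\infty=e_n$. Hence $z_n-v_\infty\ge0$ solves a linear uniformly parabolic equation nearby, and it vanishes in a backward neighborhood by the strong maximum principle.

It follows that there is a contact point at some time $t_1<0$. It also follows that the contact set is open in the half-space $\{t=t_1,\ z_n>0\}$. Being closed, it is the whole half-space. Now \eqref{HLeta} with $\eta=0$, along the lines of velocity $-pe_n$ which start at time $t_1$, gives $v_\infty\ge z_n$ for $t>t_1$. So $v_\infty=(z_n)_+$ for $t\ge t_1$.

Together with \eqref{upper}, this shows that $\varrho^{-1}v_k(\varrho t,\varrho x)$ is $\delta_0$-flat for $\varrho=\min\{1,|t_1|\}$ and large $k$. This contradicts the choice of $v_k$. \qed

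\section{Proof of Theorem \ref{main}}\label{s.main}

\subsection{Setup}
By \eqref{HL}, applied to a streamline, positivity persists along streamlines. So for $a\notin\supp\rho_0$ we have $\rho(t,\Phi_t(a))>0$ exactly when $t>h(a)$. By Proposition \ref{nondeg}, $h$ is continuous with values in $(0,\infty]$ and locally Lipschitz where it is finite. This proves (i).

The other statements are local and invariant under smooth changes of the label $a$. We fix a point of $\Gamma$, at time $t_*$, and in this section we label streamlines by their position at time $t_*$. Then $\nabla\Phi_t=I+O(|t-t_*|)$. We work in a small ball $B$ of labels around the chosen point. All times that occur below are within $C\osc_Bh$ of $t_*$, so they are as close to $t_*$ as we wish if $B$ is small. The size of $B$ depends on the solution. We call a label regular if its point on $\Gamma$ is regular.

\begin{lemma}\label{sub}
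If $B$ is small enough, the following holds. Let $B_r(a)\subset B$, $\xi\neq0$, and
\begin{equation}\label{subgr}
h(a')\ge h(a)+\xi\cdot(a'-a)-\tfrac14\eta^2|\xi|r\quad\text{for }a'\in B_r(a).
\end{equation}
Then all labels in $B_{\eta^2r/16}(a)$ are regular.
\end{lemma}

\begin{proof}
We apply \eqref{scal} along the streamline $a$, with $t_0=h(a)$, length $r'=\eta r/2$, time $\tau=|\xi|r'$ and $Oe_n=-\xi/|\xi|$. By \eqref{subgr}, $|\xi|r\le4\osc_Bh$. So $\tau$ and the time interval corresponding to $Q_{1/\eta}$ are small, and by \eqref{scalcoef} the coefficients are as in Proposition \ref{one}.

The streamline through a point $(t,x)\in Q_{1/\eta}$ has label $a+r'O\tilde a\in B_r(a)$, where $|\tilde a-x|\le\eta^2|x|/4\le\eta/4$. By \eqref{subgr}, $\tilde v(t,x)=0$ if $t\le-\tilde a_n-\eta/2$, and hence if $x_n+t\le-\eta$.

The integral in \eqref{HL} scales like $v$. Fix $\theta$ with $\theta^{1-p'}\le1+\eta/4$, and use straight lines in the new coordinates and the inequality $L(\dot x+\tilde b)\le(1+\eta/4)L(\dot x)+C_\eta|\tilde b|^{p'}$. Since $\tau$ is small, \eqref{HLeta} follows.

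By Proposition \ref{one} and Theorem \ref{flat}, the free boundary points of $\tilde v$ in $Q_{\varrho/2}$ are regular. By flatness, the streamlines with $|\tilde a|\le\varrho/8$ cross the free boundary in $Q_{\varrho/2}$. Since $\varrho\ge\eta$, the lemma follows.
\end{proof}

The lemma gives the ``if'' part of (ii). Conversely, at a regular point $D_tv=|\nabla v|^p>0$, so $h$ is smooth nearby with $\nabla h\ne0$ by the implicit function theorem.

\subsection{Growth of the arrival time}
Put
\[
\tau_a(r)=h(a)-\min_{\overline{B_r(a)}}h .
\]
The next argument is in the spirit of \cite{CF}.

\begin{lemma}\label{growth}
If $B$ is small enough, there are a constant $c_1>0$ and a universal $c>0$ such that
\[
\tau_a(r)\ge c_1r^p,\qquad \tau_a(2r)\ge(1+c)\,\tau_a(r)\qquad\text{whenever }\overline{B_{2r}(a)}\subset B .
\]
\end{lemma}

\begin{proof}
Write $\tau=\tau_a(r)$. At time $h(a)-\tau$ the solution vanishes within distance $r/2$ of the streamline $a$. Since $v$ is bounded, Proposition \ref{bar} (iii) gives the first inequality.

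Next we apply \eqref{HL}, with $\theta=\frac12$, to curves whose label moves with constant velocity and arrives at $a$ at time $h(a)$. At the end point $v=0$. This gives
\[
v(t,\Phi_t(a'))\le M:=C(r^p/\tau)^{\frac1{p-1}}\quad\text{for }a'\in \overline{B_{2r}(a)},\quad t_0\le t\le h(a)-\tau/2,
\]
where $t_0=h(a)-\tau_a(2r)$ and $C$ is universal. Choose $a_1\in\overline{B_r(a)}$ with $h(a_1)=h(a)-\tau$. At time $t_0$ the solution vanishes within distance $r/2$ of the streamline $a_1$. As $K_0\tau\le1$, Proposition \ref{bar} (iii) applies with $R=r/2$ and $s=c\tau$, for a universal $c\le\frac12$. It gives $h(a_1)\ge t_0+c\tau$, which is the second inequality.
\end{proof}

\begin{lemma}\label{hole}
For every $\Lambda>1$ there is $c_2=c_2(n,p,\gamma,\Lambda)>0$ such that the following holds. If $\overline{B_{8r}(a)}\subset B$ and $\tau_a(8r)\le\Lambda\tau_a(r)$, then $B_{8r}(a)$ contains a ball of radius $c_2r$ consisting of regular labels.
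\end{lemma}

\begin{proof}
Let $\tau=\tau_a(r)$. With $c$ from Lemma \ref{growth}, choose an even integer $k$ with $c\,2^{k-1}\ge\Lambda$, and put
\[
f(a')=\tau\Big(1+\frac c2\Big(\frac{|a'-a|}{2r}\Big)^k\Big).
\]
The function $h-h(a)+f$ is nonnegative for $|a'-a|\le r$ and for $4r\le|a'-a|\le8r$. At a minimum point of $h$ in $\overline{B_{2r}(a)}$ it is at most $-(1+c)\tau+(1+c/2)\tau<0$. So its minimum over $\overline{B_{8r}(a)}$ is attained at a point $a_1$ with $r<|a_1-a|<4r$. With $\xi=-\nabla f(a_1)\ne0$ we get
\[
h(a')\ge h(a_1)+\xi\cdot(a'-a_1)-C_k|\xi|\,\frac{|a'-a_1|^2}{r}\quad\text{in }B_r(a_1),
\]
where $C_k\ge1$. Now apply Lemma \ref{sub} in the ball of radius $\eta^2r/(4C_k)$ around $a_1$.
\end{proof}

\subsection{The dimension of the singular set}
Fix an odd integer $N_0\ge20\sqrt n$, and then $\Lambda$ with
\begin{equation}\label{Lam}
N_0^{-n}\log\Lambda>(p+1)\log N_0 .
\end{equation}
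Let $I\subset B$ be a closed cube of side $\ell(I)$, and let $I_0$ be the concentric cube of side $\ell(I)/N_0$. We define the children of $I$ as follows.

If $\osc_{I_0}h<\Lambda^{-1}\osc_Ih$, we divide $I$ into $N_0^n$ equal closed cubes and keep all of them. One of them is $I_0$.

Otherwise, let $a$ be a maximum point of $h$ in $I_0$ and let $r$ be the diameter of $I_0$. Then $\overline{B_{8r}(a)}\subset I$ and
\[
\tau_a(8r)\le\osc_Ih\le\Lambda\osc_{I_0}h\le\Lambda\tau_a(r).
\]
By Lemma \ref{hole} there is a universal $N_1\ge2$ such that, when $I$ is divided into $N_1^n$ equal closed cubes, one of them consists of regular labels. We discard that cube and keep the others.

In both cases the children cover the singular labels of $I$. Give a cube the weight
\[
W(I)=\ell(I)^{n-(p+1)\ve}\,(\osc_Ih)^\ve .
\]
The total weight of the children, divided by $W(I)$, is at most
\[
N_0^{(p+1)\ve}\big(1-N_0^{-n}(1-\Lambda^{-\ve})\big)\qquad\text{or}\qquad N_1^{(p+1)\ve}(1-N_1^{-n}),
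\]
respectively. The first expression equals $1$ at $\ve=0$ and has negative derivative there, by \eqref{Lam}. So both are less than $1$ for a small universal $\ve>0$, and the total weight of the $k$-th generation tends to zero. By Lemma \ref{growth}, $\osc_Ih\ge c_1(\ell(I)/4)^p$, so that $\ell(I)^{n-\ve}\le CW(I)$. Hence the singular labels form an $\cH^{n-\ve}$ null set.

The parametrization of $\Gamma$ by labels is locally Lipschitz, so $\cH^{n-\ve}(\Sigma)=0$. Eilenberg's inequality for the function $t$ gives the statement on time sections. This proves (iii). \qed

\section{Proof of Proposition \ref{imp}}\label{s.imp}

It suffices to find universal $r$ and $C$ such that every sequence $v_k$ as in the proposition, with $\delta=\delta_k\to0$, has a subsequence which satisfies the conclusion. We use the coordinates $(t,z)$ and put
\[
u_k=(v_k-z_n)/\delta .
\]
By flatness, $|u_k|\le1$ on $\supp v_k\cup\{z_n\ge0\}$.

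\subsection{Interior estimates}
Take a point of $Q_{3/4}$ with $z_n=s\ge K\delta$, where $K$ is a large universal constant. Dilate $t$, $x$ and $v_k$ by the factor $1/s$ around this point. On a cylinder of universal size the new solution is bounded above and below, and is within $\delta/s\le1/K$ of the traveling wave. By (F2) and interpolation, $|\nabla v_k-e_n|\le\frac12$ on a smaller cylinder. There $v_k-z_n$ solves a linear uniformly parabolic equation with H\"older continuous coefficients and right-hand side $O(\delta^2)$. Hence
\begin{equation}\label{gradu}
|\nabla u_k|\le C/z_n\quad\text{in }Q_{3/4}\cap\{z_n\ge K\delta\},
\end{equation}
and $u_k$, $\nabla u_k$ are locally equicontinuous in $\{z_n>0\}$. Along a subsequence, $u_k\to u$ and $\nabla u_k\to\nabla u$ locally uniformly in $Q_{3/4}\cap\{z_n>0\}$, with $|u|\le1$.

\subsection{The limit equation}
Let $\beta=1/\gamma$. The traveling wave has the stationary density $(z_n)_+^\beta$. So for a test function $\zeta$ supported in $Q_{3/4}$, equation \eqref{eq} gives
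\[
\iint\frac{\rho_k-(z_n)_+^\beta}{\delta}\,\dt\zeta-\rho_k\frac{|\nabla v_k|^{p-2}\nabla v_k-e_n}{\delta}\cdot\nabla\zeta\;dz\,dt=O(\delta).
\]
For $z_n\ge K\delta$ the integrand is bounded by the integrable function $Cz_n^{\beta-1}$, by \eqref{gradu}. For $z_n\le-K\delta$ it vanishes. In the remaining layer $\rho_k\le C\delta^\beta$. Moreover, the mean of $\rho_k|\nabla v_k|^{p-1}=c|\nabla\rho_k^m|^{p-1}$ over cylinders of size $\delta$ in the layer is at most $C\delta^\beta$, by (F1) applied after dilation by $1/\delta$. So the layer contributes $O(\delta^\beta)$, and in the limit
\begin{equation}\label{weak}
\iint_{z_n>0}\beta z_n^{\beta-1}u\,\dt\zeta-z_n^\beta A_0\nabla u\cdot\nabla\zeta\;dz\,dt=0 .
\end{equation}
Note that $\zeta$ need not vanish on $\{z_n=0\}$.

Let $\hat u$ be a mollification of $u$ in $(t,z')$. It satisfies \eqref{weak} in a slightly smaller set, and its derivatives in $(t,z')$ are bounded. Integrating in $z_n$ we obtain
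\[
(p-1)\dn\hat u(t,z)=\int_0^1\big(\beta\sigma^{\beta-1}\dt\hat u-z_n\sigma^\beta\Delta'\hat u\big)(t,z',\sigma z_n)\,d\sigma .
\]
Iterating this identity shows that $\hat u$ is smooth up to $\{z_n=0\}$. It solves
\[
\dt\hat u=\gamma z_n\tr(A_0\nabla^2\hat u)+(p-1)\dn\hat u .
\]
We apply (F4) with $\alpha=\frac12$ and remove the mollification. Thus $u$ has a universal $C^{1,1/4}$ bound in $(t,z)$, up to $\{z_n=0\}$, in a universal neighborhood of the origin, and
\begin{equation}\label{bc}
\dt u=(p-1)\dn u\quad\text{on }\{z_n=0\}.
\end{equation}

\subsection{Convergence up to the free boundary}
Extend $u$ to $z_n<0$ by its boundary values. We claim that for every $\sigma\in(0,\frac14)$ and large $k$,
\begin{equation}\label{unif}
\big(z_n+\delta(u-4\sigma)\big)_+\le v_k\le\big(z_n+\delta(u+4\sigma)\big)_+
\end{equation}
in a smaller universal neighborhood of the origin. For $z_n\le-2\delta$ all three terms vanish. For $z_n\ge\kappa$, with any fixed $\kappa>0$, the claim follows from uniform convergence. For the layer in between, fix $(t_0,z_0')$, let $u_0=u(t_0,z_0',0)$, and consider
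\begin{gather*}
Q=\{t_0-\varrho\le t\le t_0,\ |z'-z_0'|\le\varrho,\ -2\delta\le z_n\le\kappa\},\\
\varphi^\pm=z_n+\delta(u_0\pm\psi),\qquad
\psi=\sigma+3\,\frac{|z'-z_0'|^2+(t-t_0)^2}{\varrho^2}+\Lambda(\kappa-z_n).
\end{gather*}
Choose $\varrho$ so small that $|u-u_0|\le\sigma/2$ on $Q$ whenever $\kappa\le\varrho$. By \eqref{lin} we can choose $\Lambda=\Lambda(\varrho)$ so that $\pm\cE[\varphi^\pm]>0$ on $Q$ for large $k$. Finally choose $\kappa\le\varrho$ with $\Lambda\kappa\le\sigma$. None of these choices depends on $(t_0,z_0')$.

On the face $z_n=\kappa$ we have $|u_k-u_0|<\sigma\le\psi$ for large $k$. The face $z_n=-2\delta$ misses $\supp v_k$, and $\varphi^-<0$ there. On the rest of $\partial'Q$ we have $\psi>3$, and the required inequalities follow from flatness. Proposition \ref{bar} gives $(\varphi^-)_+\le v_k\le(\varphi^+)_+$ on $Q$. Evaluating at $(t,z')=(t_0,z_0')$ we obtain \eqref{unif}.

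\subsection{Improved flatness}
The origin is a free boundary point of $v_k$, so \eqref{unif} implies $u(0)=0$. Put $\xi=e_n+\delta\nabla u(0)$. By \eqref{bc},
\[
\xi\cdot x+|\xi|^pt=z_n+\delta\big(\nabla u(0)\cdot z+\dt u(0)\,t\big)+O(\delta^2).
\]
On $Q_{2r}\cap\{z_n\ge-2\delta\}$ this differs from $z_n+\delta u$ by at most $C\delta r^{5/4}+C\delta^2$. Fix a universal $r$ with $Cr^{1/4}\le\frac18$, and take $\sigma=r/64$. Then \eqref{unif} gives the conclusion in this set for large $k$. In the rest of $Q_{2r}$ we have $v_k=0$ and, $r$ being small, $\xi\cdot x+|\xi|^pt<0$. \qed

\section{Von Mises transform and proof of Theorem \ref{flat}}\label{s.mises}

\subsection{Iteration}
Let $\delta_0=\min\{\delta_1,1\}/12$, and let $P_0=(t_0,x_0)\in Q_{1/2}$ be a free boundary point. The rescaling \eqref{scal} along the streamline through $P_0$, with length and time $\frac14$, is $12\delta_0$-flat.

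If $v$ and $\xi$ are as in Proposition \ref{imp}, with $\delta_1$ small, and $Oe_n=\xi/|\xi|$, then
\[
(r|\xi|)^{-1}v\big(r|\xi|^{1-p}t,\ rOx\big)
\]
is $\delta/2$-flat; note that the bound for $|\nabla b|+|G|$ is multiplied by at most $2r\le\frac14$. So we can iterate, and the corrections to the slope form a geometric series. Let $\alpha=\log2/\log(1/r)\in(0,1)$. We replace the streamline by its tangent line, which causes a quadratic error. We obtain $\xi$ with $|\xi-e_n|\le C\delta_0$ such that
\begin{equation}\label{expan}
\big(l(P)-C|P-P_0|^{1+\alpha}\big)_+\le v(P)\le\big(l(P)+C|P-P_0|^{1+\alpha}\big)_+
\end{equation}
for $P=(t,x)$ near $P_0$, where
\[
l(t,x)=\xi\cdot(x-x_0)+\big(|\xi|^p+b(P_0)\cdot\xi\big)(t-t_0).
\]
From here on constants may depend on derivatives of $b$ and $G$, but not on $P_0$.

Let $P\in\{v>0\}$ have small Euclidean distance $d$ from the free boundary, attained at $P_0\in Q_{1/2}$. The ball of radius $d$ around $P$ lies in $\{v>0\}$. So \eqref{expan} shows that $l(P)$ and $v(P)$ are comparable to $d$. We dilate by $1/d$ and argue as for \eqref{gradu}. The dilation of $v-l$ is $O(d^\alpha)$, and it solves a uniformly parabolic equation whose right-hand side is $O(d)$ with all derivatives. Therefore
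\begin{equation}\label{weighted}
|\nabla_{t,x}^k(v-l)(P)|\le C_k\,v(P)^{1+\alpha-k},\qquad k\ge1 .
\end{equation}
In particular, if $\delta_1$ is small, $\dn v\ge\frac12$ in $\{v>0\}$ near the free boundary.

\subsection{The transformed equation}
Near a free boundary point we can now use $y=(x',v)$ as independent variable and $x_n=U(t,y)$ as unknown, as in \cite{DH,Koch,KKV}. By \eqref{weighted}, $|\nabla_{t,y}^kU|\le Cy_n^{1+\alpha-k}$ for $k=2,3$. Hence $\nabla_{t,y}U$ and $y_n\nabla^2U$ are $C^\alpha$ up to $\{y_n=0\}$, and the latter vanishes there. So $U\in C^{2+\alpha}_s$.

Put $q=\dn U$. We have $\nabla v=(-\nabla'U,1)/q$, $\dt v=-\dt U/q$ and $\nabla^2v=-q^{-1}(\partial_xy)^T\,\nabla^2U\,\partial_xy$. So \eqref{press} becomes
\begin{equation}\label{mises}
\dt U=y_na^{ij}(\nabla U)\partial_{ij}U+F(t,y,U,\nabla U),
\end{equation}
where $a^{ij}$ is smooth and positive definite and
\[
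F=-(1+|\nabla'U|^2)^{p/2}q^{1-p}+b'\cdot\nabla'U-b_n-y_nq\,g .
\]
On $\{y_n=0\}$ we have $\partial F/\partial q>0$.

\subsection{Tangential derivatives}
We call derivatives in $(t,y')$ tangential. A tangential difference quotient of $U$ is bounded and solves a linear equation as in (F4). Its coefficients and right-hand side are bounded in $C^\alpha_s$, since they contain $\nabla^2U$ only through $y_n\nabla^2U$. Hence the first tangential derivatives of $U$ belong to $C^{2+\alpha}_s$.

A tangential derivative of order $k$ solves the linearization of \eqref{mises}, with a right-hand side that is a smooth function of $(t,y)$ and of tangential derivatives of order less than $k$ of $U$, $\nabla U$ and $y_n\nabla^2U$. So the argument can be repeated. By induction, all tangential derivatives of $U$ are locally in $C^{2+\alpha}_s$.

\subsection{Normal derivatives}
We write \eqref{mises} as
\begin{equation}\label{ode}
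y_n\dn q=f(t,y,U,\dt U,\nabla'U,\nabla'^2U,q)+y_n\sum_{i<n}f_i(\nabla U)\,\partial_iq .
\end{equation}
On $\{y_n=0\}$ we have $\dt U=F$, and hence $\partial f/\partial q=-(\partial F/\partial q)/a^{nn}$. So $\partial f/\partial q\le-c<0$ near the boundary.

We show by induction on $k$ that all tangential derivatives of $q,\dots,\dn^kq$ and of $y_n\dn^{k+1}q$ are bounded. This is known for $k=0$. Assume it for $k-1$. Let $u$ be a tangential derivative of $\dn^kq$, and assume, by a second induction, that those of lower order are bounded. Differentiating \eqref{ode} gives
\[
y_n\dn u+(k-\partial f/\partial q)\,u=O(1),
\]
because in the last term of \eqref{ode} a factor with $k$ normal derivatives of $q$ always comes with the factor $y_n$. Nonzero solutions of the homogeneous equation grow at least like $y_n^{-1-c}$ as $y_n\to0$, whereas $y_nu$ is bounded. So variation of constants gives
\[
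|u|\le C\int_0^{y_n}(s/y_n)^{1+c}\,\frac{ds}s\le C .
\]
Then $y_n\dn u$ is bounded as well, which completes the induction.

Thus $U$ is $C^\infty$ up to $\{y_n=0\}$. The free boundary is the graph $x_n=U(t,x',0)$, and Theorem \ref{flat} follows. \qed

\section{Proof of Propositions \ref{harn} and \ref{nondeg}}\label{s.bern}

\subsection{The linearized operator}
In this section $v$ denotes one of the positive approximations $v_j$ of (F3), and constants do not depend on $j$. We compute at points where $\nabla v\ne0$; in case (B) this restriction is needed only when we differentiate $|\nabla v|$. Let $\nu=\nabla v/|\nabla v|$ and
\[
H=|\nabla v|^p,\quad A=|\nabla v|^{p-2}\big(I+(p-2)\nu\otimes\nu\big),\quad W=A\nabla^2v,\quad w=\tr W=\Delta_pv .
\]
Note that $\tr W^2=|A^{1/2}\nabla^2v\,A^{1/2}|^2\ge c|W|^2$. Put
\[
\cL f=D_tf-\gamma v\dv(A\nabla f)-p|\nabla v|^{p-2}\nabla v\cdot\nabla f .
\]
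From \eqref{press} and its derivatives we get
\begin{align}
\cL\,\partial_kv&=\gamma w\,\partial_kv+O(|\nabla v|+v),\label{L1}\\
\cL\,D_tv&=\gamma w\,D_tv+O(v|W|+H+|D_tv|+v),\label{L2}\\
\cL\,v&=(2-p)D_tv-H+O(v).\label{L3}
\end{align}
The error terms are absent in case (A). In case (B) they come from $gv$ and from the commutators
\[
D_t\partial_kv=\partial_kD_tv+\partial_kb\cdot\nabla v,\qquad
D_t\Delta v=\Delta D_tv+2\partial_kb^i\,\partial_{ik}v+\Delta b\cdot\nabla v .
\]
For a smooth function $\Psi$ the chain rule gives
\begin{equation}\label{chain}
\cL\,\Psi(\nabla v)=\Psi'(\nabla v)\cdot\cL\nabla v-\gamma v\tr\big(\Psi''(\nabla v)\,\nabla^2v\,A\,\nabla^2v\big).
\end{equation}
In particular $\cL H=p\gamma wH-p\gamma v\tr W^2+O(H+v)$.

\subsection{Proof of Proposition \ref{harn}}
Let $X=H/v$, $Y=D_tv/v$, $\alpha=1/\theta$ and $F=X-\alpha Y$. Then $\gamma w=Y-X-g$. At a point where $\nabla F=0$ we have $v\cL F=\cL H-\alpha\cL D_tv-F\cL v$. Hence, up to an error $O(1+X+|Y|+|W|)$ in case (B),
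\begin{equation}\label{LF}
\begin{split}
\cL F&=(Y-X)(pX-\alpha Y)+(X-\alpha Y)\big((p-2)Y+X\big)-p\gamma\tr W^2\\
&=-(p-1)\big((X-Y)^2+(\alpha-1)Y^2\big)-p\gamma\tr W^2 .
\end{split}
\end{equation}
Since $\alpha>1$, the right-hand side is negative definite in $(X,Y,W)$ and absorbs the error. So $\cL F\le-cF^2+C$ at such a point.

Let $0<t_0<T$, and consider the supremum of $(t-t_0)F$ on the torus for $t_0\le t\le T$. In case (B) it is attained. In case (A) we take it over $\{\nabla v\neq0\}$. By (F3), $Y\ge-1/((p-1)t)$, so that
\[
(t-t_0)F\le(t-t_0)X+\frac\alpha{p-1}.
\]
As $X$ is continuous, the supremum is either at most $\alpha/(p-1)$, or it is attained at a point with $\nabla v\ne0$. At a positive maximum, $\cL F\ge-F/(t-t_0)$. In all cases we obtain $(t-t_0)F\le C$. Thus
\begin{equation}\label{LY}
D_tv\ge\theta|\nabla v|^p-Kv\quad\text{for }2t_0\le t\le T .
\end{equation}
In case (A) this remains true where $\nabla v=0$, by (F3), if $D_tv$ is read as a lower Dini derivative.

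Since $\nabla v$ is continuous, the lower Dini derivative of $v$ along a smooth curve is at least
\[
\theta|\nabla v|^p+(\dot x+b)\cdot\nabla v-Kv\ge-\theta^{1-p'}L(\dot x+b)-Kv .
\]
We integrate and let $j\to\infty$. This gives \eqref{HL}.

In case (A) we may also take $\alpha=1$. Then $F=-\gamma w$, and \eqref{LF} gives $\cL F\le-(p-1)F^2$. The same argument yields $(t-t_0)F\le1/(p-1)$. Letting $t_0\to0$ and $j\to\infty$, with the help of (F2), we get \eqref{ABest}. \qed

\subsection{Proof of Proposition \ref{nondeg}: an initial bound}
Suppose that $\overline{B_{3r}(a_0)}$ does not meet $\supp\rho_0$. On this ball $v(0,\cdot)$ equals the constant $\omega=j^{-\gamma}$. By (F3) and estimate \eqref{floor} of Section \ref{s.bar}, there is $t_0>0$ such that
\[
c\,\omega\le v(t,\Phi_t(a))\le2\omega\quad\text{for }a\in B_{2r}(a_0),\ 0\le t\le t_0 .
\]
In particular $h\ge t_0$ on $B_{2r}(a_0)$. We claim that
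\begin{equation}\label{init}
|\nabla v|\le Cv\quad\text{at time }t_0\text{ on }\Phi_{t_0}(B_r(a_0)).
\end{equation}

In case (A), the function $v/\omega$ solves the same equation in the time variable $s=\omega^{p-1}t$. It remains a solution in $B_{2r}(a_0)$ when extended by $1$ to $s<0$. So \eqref{init} follows from (F2).

In case (B), put $s=\omega t$ and write
\[
v(t,\Phi_t(a))=\omega\,u(s,a)\exp\int_0^tg(\sigma,\Phi_\sigma(a),0)\,d\sigma .
\]
Then $u$ lies between positive constants and $u(0,\cdot)=1$. Since $g(t,x,v)-g(t,x,0)=O(\omega)$, it satisfies $\partial_su=u\,a^{ik}(s,a)\partial_{ik}u+O(1+|\nabla u|^2)$, where $a^{ik}$ is uniformly elliptic with bounded spatial derivatives. So \eqref{init} follows from the local gradient estimate up to the initial time for such equations \cite[Chapter V, \S3]{LSU}.

\subsection{Proof of Proposition \ref{nondeg}: propagation}
Take $K$ as in \eqref{LY} for $\theta=\frac12$ and the time interval $[t_0,T]$, and put $Z=D_tv+(K+1)v$. Then $Z\ge\frac12H+v$, and consequently
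\begin{equation}\label{Z}
|D_tv|+v|w|+v|\nabla v|^{p-1}\le CZ .
\end{equation}
Let $\chi\ge0$ be a smooth function of the label, supported in $B_r(a_0)$ and equal to $1$ on $B=B_{r/2}(a_0)$. As a function of $(t,x)$ it satisfies $D_t\chi=0$ and $|\nabla\chi|^2\le C\chi$. We show that
\begin{equation}\label{bern}
E:=\chi|\nabla v|-\Lambda(t)Z<0\quad\text{for }t_0\le t\le T,\qquad\Lambda(t)=\Lambda_0e^{\Lambda_0t},
\end{equation}
if $\Lambda_0\ge1$ is large. By \eqref{init} this holds at $t_0$. Where $E\ge0$ we have $\chi|\nabla v|\ge v\ge c\,\omega$. So if \eqref{bern} fails, there is a first point where $E=0$, and at this point $\chi>0$, $\nabla v\ne0$ and $(\cL-\gamma w)E\ge0$.

Let $S=|\nabla v|^{p-2}|(I-\nu\otimes\nu)\nabla^2v|$. The only entry of $\nabla^2v$ that does not occur in $S$ is $\partial_{\nu\nu}v$, and it can be recovered from $w$. So $|W|\le C(S+|w|)$. By \eqref{L1} and \eqref{chain},
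\[
(\cL-\gamma w)|\nabla v|\le-c\,v|\nabla v|^{1-p}S^2+C(|\nabla v|+v).
\]
The terms in $(\cL-\gamma w)(\chi|\nabla v|)$ that contain derivatives of $\chi$ are
\[
|\nabla v|\,\cL\chi-2\gamma vA\nabla\chi\cdot\nabla|\nabla v|=O\big(v|\nabla v|^{p-1}+v|W||\nabla\chi|+H\big).
\]
Also $(\cL-\gamma w)Z=O(vS+Z)$, by \eqref{L2}, \eqref{L3} and \eqref{Z}. At our point $\chi|\nabla v|=\Lambda Z$. Using \eqref{Z} and then Young's inequality, we find
\[
\begin{split}
(\cL-\gamma w)E&\le-c\chi v|\nabla v|^{1-p}S^2+C(|\nabla\chi|+\Lambda)vS+(C\Lambda-\Lambda')Z\\
&\le C\,\frac{|\nabla\chi|^2+\Lambda^2}{\chi}\,v|\nabla v|^{p-1}+(C\Lambda-\Lambda')Z .
\end{split}
\]
Since $\Lambda v\le\Lambda Z=\chi|\nabla v|$, we have $\Lambda^2v|\nabla v|^{p-1}/\chi\le\Lambda H\le2\Lambda Z$. So the right-hand side is at most $(C-\Lambda_0)\Lambda Z$, which is negative for large $\Lambda_0$. This contradiction proves \eqref{bern}.

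By \eqref{bern}, and by \eqref{LY} at critical points, $e^{(K+1)t}v$ is nondecreasing on $[t_0,T]$ along every curve $\Phi_t(a(t))$ with $a(t)\in B$ and $|\dot a|\le1/C$. This property survives the limit $j\to\infty$. So positivity at $(t,\Phi_t(a))$ implies positivity on the streamline $a'$ at time $t+C|a'-a|$, as long as this time is less than $T$. Letting $t\downarrow h(a)$ proves the proposition. \qed

\section{Proof of Proposition \ref{bar}}\label{s.bar}

\subsection{Lower barriers}
Let $v_j\to v$ be positive solutions. For large $j$ we have $v_j>\varphi$ on $\partial'Q$. At a first contact point in $Q$ we would have $v_j=\varphi>0$ and $\nabla v_j=\nabla\varphi\ne0$. Then $v_j$ is smooth there by (F2), and \eqref{press} gives $\cE[\varphi]\ge0$, which is impossible. This proves (ii).

\subsection{Upper barriers}
We move the contact point into $\{v>0\}$. Fix $\mu\in(0,1)$ with $\mu\gamma\le1$, and for small $\lambda>0$ put
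\[
\Theta(s)=s+\frac{\lambda^\mu s^{1-\mu}}{1-\mu}+\lambda^2\log s,\qquad
\Theta'(s)=1+\Big(\frac\lambda s\Big)^\mu+\frac{\lambda^2}s .
\]
It suffices to show that $\Theta(v)<\varphi$ in $Q\cap\{v>0\}$ for all small $\lambda$. The set where this fails is a compact subset of $\{v>0\}$, since $\Theta(0+)=-\infty$. It misses $\partial'Q$, since $\Theta(v)\le v+o(1)$.

Suppose that this set is nonempty for a sequence $\lambda\to0$, and take an earliest point of it. There $\Theta^{-1}(\varphi)$ touches $v$ from above, and $\nabla v=\sigma\nabla\varphi\neq0$ with $\sigma=1/\Theta'(v)\in(0,1)$. So \eqref{press} holds classically and gives
\begin{equation}\label{touch}
D_t\varphi\le\gamma v\sigma^{p-2}\Delta_p\varphi+\frac{gv}\sigma+N|\nabla\varphi|^p,\qquad
N=\sigma^{p-1}+\gamma(p-1)\sigma^p\Big(\mu\Big(\frac\lambda v\Big)^\mu+\frac{\lambda^2}v\Big).
\end{equation}
We have $\sigma(\lambda/v)^\mu\le1-\sigma$ and $\sigma^{p-1}(1+(p-1)(1-\sigma))\le1$. Further, $\sigma^p\lambda^2/v\to0$. This is clear if $v\ge\lambda^{3/2}$, and otherwise it follows from $\sigma\le\lambda^{\mu/2}$ and $\sigma\lambda^2/v\le1$. So $N\le1+o(1)$. Also $v/\sigma=v+o(1)$.

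Let the contact points converge to $P\in Q$. If $v(P)>0$, then $\sigma\to1$ and $\varphi(P)=v(P)$. If $v(P)=0$, then $\varphi(P)\le0$ and the first two terms on the right of \eqref{touch} tend to zero. In both cases $\cE[\varphi](P)\le0$, a contradiction. This proves (i).

\subsection{Finite speed}
We first consider the approximations $v_j$ of (F3), and allow $t_0=0$. Suppose that $v_j\le2M$ in the tube and $v_j\le\omega$ on its bottom, where $\omega>0$. Put
\[
\psi=2^{(t-t_0)/s}\Big(\omega+2M\,\frac{|x-\Phi_t(a)|^{p'}}{R^{p'}}\Big).
\]
Then $|\nabla\psi|^{p-2}\nabla\psi=k(t)(x-\Phi_t(a))$ with $0\le k\le CM^{p-1}R^{-p}$. Hence
\[
\Delta_p\psi=nk,\qquad|\nabla\psi|^p\le p'k\psi,\qquad D_t\psi\ge\Big(\frac{\log2}s-p'K_0\Big)\psi .
\]
So $\psi$ is a positive weak supersolution if $c_0$ is small. It lies above $v_j$ on the parabolic boundary of the tube, strictly so on the lateral part. The comparison principle for positive solutions \cite{AL} gives
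\begin{equation}\label{floor}
v_j(t,\Phi_t(a))\le2\omega\quad\text{for }t_0\le t\le t_0+s .
\end{equation}
Under the hypotheses of (iii) this applies for large $j$ with $\omega$ as small as we like. This proves (iii). \qed

\section{Global solutions of the doubly nonlinear equation}\label{s.glob}

We now prove Theorem \ref{global}. Here $b=0$, $G=0$, and labels are points of space.

\subsection{The equation for the arrival time}
Near a regular point let $q=|\nabla v|$, $\nu=\nabla v/q$ and
\[
w=\Delta_pv=q^{p-1}\dv\nu+(p-1)q^{p-2}\partial_\nu q .
\]
On the free boundary, \eqref{press} and its derivative in the direction $\nu$ give
\[
\dt v=q^p,\qquad\dt q=\gamma qw+pq^{p-1}\partial_\nu q .
\]
Hence $\nabla h=-q^{1-p}\nu$ and $|\nabla h|^{p'-2}\nabla h=-\nu/q$, where the right-hand sides are evaluated at $(h(x),x)$. Since $\dt\nu\cdot\nu=0$, taking the divergence gives
\[
\Delta_{p'}h=-\frac{\dv\nu}q+\frac{\partial_\nu q-q^{1-p}\dt q}{q^2}=-(1+\gamma)\,\frac{w}{q^{p}}=-(1+\gamma)\,|\nabla h|^{p'}w .
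\]
By \eqref{ABest}, $\Delta_{p'}h\le(1+1/\gamma)(p'-1)|\nabla h|^{p'}/h$. This says precisely that $f=h^{-1/\gamma}$ satisfies $\Delta_{p'}f\ge0$ at regular points.

If a smooth function with nonzero gradient touches $f$ from above, then the point is regular by Theorem \ref{main} (ii). So $f$ is a viscosity subsolution in the sense of \cite{JLM}, where only such test functions are used. By \cite{JLM}, $f$ is $p'$-subharmonic. Thus $\mu=\Delta_{p'}f$ is a nonnegative Radon measure in $\Omega$.

\subsection{Singular points of finite speed}
The set where $\limsup_{r\to0}r^{1-n}\mu(B_r(x))>0$ has $\sigma$-finite $\cH^{n-1}$ measure. Let $x$ lie outside this set. The functions $f_r(y)=(f(x+ry)-f(x))/r$ are uniformly Lipschitz, and the measures $\Delta_{p'}f_r$ tend to zero in mass on bounded sets.

Let $f_0$ be a locally uniform limit along a sequence $r\to0$. Testing with $f_r-f_0$ times a cutoff shows that the gradients converge strongly. So $f_0$ is a Lipschitz $p'$-harmonic function in $\R^n$, and it is linear by the interior $C^{1,\alpha}$ estimate. If some such limit is nonzero, then \eqref{subgr} holds at arbitrarily small scales and $x$ is regular. Otherwise $h$ is differentiable at $x$ with $\nabla h(x)=0$. This proves (i).

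\subsection{Flatness for large times}
Let $\lambda=1/(p+n\gamma(p-1))$. The Barenblatt solution with the same mass as $\rho$ has the pressure
\[
V(t,x)=t^{-n\gamma\lambda}\Big(C_0-\frac{\lambda^{p'-1}}{p'}\,|xt^{-\lambda}|^{p'}\Big)_+ .
\]
The difference between $\rho(t,\cdot)$ and $V^{1/\gamma}(t,\cdot)$ tends to zero in $L^1(\R^n)$ as $t\to\infty$; see \cite{KV} for $m=1$ and \cite{Ag} in general. Comparison with a larger, time-shifted Barenblatt solution gives $\rho\le C(1+t)^{-n\lambda}$ and $\supp\rho(t,\cdot)\subset B_{C(1+t)^\lambda}$. By (F1), the pressures $v_k$ of the solutions $k^{n\lambda}\rho(kt,k^\lambda x)$ therefore converge to $V$ as $k\to\infty$, locally uniformly for $t>0$.

Moreover, $v_k$ vanishes for large $k$ near any given point $(t_1,x_1)\notin\supp V$ with $t_1>0$. Indeed, take a ball $B$ around $x_1$ and $t_2>t_1$ such that $[0,t_2]\times\overline B$ misses $\supp V$. By the bound on the supports, $v_k(t_0,\cdot)=0$ on $B$ for a small $t_0\in(0,t_1)$ and all large $k$. Since $v_k\to0$ uniformly on $[t_0,t_2]\times B$, Proposition \ref{bar} (iii) with $K_0=0$ gives the assertion.

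The function $V$ is smooth and non-degenerate up to its free boundary. So after a fixed rescaling \eqref{scal} it is $\delta_0/2$-flat around each of its free boundary points at time $1$. By the two preceding paragraphs, $v_k$ is $\delta_0$-flat in the same cylinders for all large $k$, and its free boundary at time $1$ is covered by the corresponding half-size cylinders. By Theorem \ref{flat}, all free boundary points of $\rho$ at time $k$ are regular. This proves (ii). \qed

\end{document}
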